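\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\DeclareMathOperator{\IKM}{\mathbf{IKM}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ev}{ev}
\newcommand{\D}{\,\mathrm d}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Remark}]}{\hfill$\square$\end{trivlist}}
\numberwithin{equation}{section}

\begin{document}

\title{Gram Determinants and Linear Independence of Bessel Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

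\begin{abstract}
We prove that the Bessel moments $\int_0^\infty[K_0(t)]^nt^{2j+1}\D t$ with $n\le B$ and $j\ge0$ span a $\Q$-vector space of dimension $\gg\sqrt{B/\log B}$, and that a positive proportion of them are irrational. Both statements persist for even powers of $t$, and for any fixed number of $I_0$ factors. When the number of $I_0$ factors also varies, the dimension is $\gg B/\sqrt{\log B}$.
\end{abstract}

\maketitle

\section{Introduction}

Write $I_0$ and $K_0$ for the two standard solutions of the modified Bessel equation of order zero. For integers $0\le a<b$ and $c\ge0$, consider the Bessel moment
\begin{equation}
\IKM(a,b;c):=\int_0^\infty[I_0(t)]^a[K_0(t)]^bt^c\D t .
\end{equation}
The moments with $a=0$ and $a=1$ include the equal-mass vacuum and on-shell sunrise diagrams of two-dimensional quantum field theory, at every loop order \cite{BBBG,Broadhurst}. Up to rational factors, those with $a=0$ are also the Ising-class integrals $C_{n,k}$ \cite{BS}. We sort the moments by the number $n=a+b$ of Bessel factors and by the parity of $c$, and put
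\begin{equation}
W_\sigma(a,n):=\Span_\Q\{\IKM(a,n-a;2j+\sigma-1)\mid j\in\Z_{\ge0}\},\qquad \sigma\in\{1,2\},\quad 0\le a<\frac n2 .
\end{equation}

Many relations among these numbers have been established. The Borwein--Salvy recurrence \cite{BS} gives $\dim_\Q W_\sigma(a,n)\le\lceil n/2\rceil$. Zhou proved the sum rules conjectured by Bailey--Borwein--Broadhurst--Glasser \cite{ZhouHT}, the determinant formulae of Broadhurst--Mellit \cite{ZhouDet}, and sharper upper bounds for dimensions \cite{ZhouQ}. Fres\'an--Sabbah--Yu \cite{FSY} obtained quadratic relations by viewing Bessel moments as periods of Kloosterman motives.

Much less is known about the \emph{absence} of relations, and what is known comes from explicit evaluations. For instance, $\IKM(0,4;1)=\frac78\zeta(3)$ is irrational by Ap\'ery's theorem \cite{Apery}, and $\IKM(0,3;1)=\frac34L(2,\chi_{-3})$ is irrational by the theorem of Calegari--Dimitrov--Tang \cite{CDT}. The powers of $\pi$ in the determinant formulae force some moments with $a\ge1$ to be transcendental, but they give no information on the vacuum case $a=0$. As far as we know, the following two problems have been open.

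\begin{problem}[Linear independence]\label{pb:dim}
Do the vacuum moments span an infinite-dimensional vector space over $\Q$? Is this at least true of all Bessel moments taken together?
\end{problem}

\begin{problem}[Irrationality]\label{pb:irr}
Is there an irrational vacuum moment with five or more Bessel factors?
\end{problem}

We answer both problems in the affirmative, and quantitatively. For either value of $\sigma$, every $a\ge0$ and every integer $B\ge\max\{32,16a\}$, we prove that
\begin{equation}\label{eq:main1}
\dim_\Q\sum_{n:\,2a<n\le B}W_\sigma(a,n)\ \ge\ \frac1{1000}\sqrt{\frac{B}{(a+1)\log B}} .
\end{equation}
If $a$ varies as well, then for $B\ge32$ we have
\begin{equation}\label{eq:main2}
\dim_\Q\sum_{(a,n):\,0\le 2a<n\le B}W_\sigma(a,n)\ \ge\ \frac{B}{4000\sqrt{\log B}} .
\end{equation}
Moreover, for fixed $a$ and $\sigma$, there is a set of integers $n$ of positive lower density, with gaps $O(\log n)$, on which
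\begin{equation}\label{eq:main3}
\#\{j\in\Z_{\ge0}\mid \IKM(a,n-a;2j+\sigma-1)\in\Q\}<\frac n2 .
\end{equation}
We have made no attempt to optimize the constants.

The model for \eqref{eq:main1} is the Ball--Rivoal theorem on odd zeta values \cite{BR}. Fischler \cite{Fischler} improved its logarithmic bound to one of the same shape as \eqref{eq:main1}, using Siegel's lemma and a zero estimate of Shidlovskii's type \cite{Shidlovskii}. Fischler--Rivoal \cite{FR} extended the Ball--Rivoal theorem to polylogarithmic twists of one fixed $G$-function, a setting that does not include the growing symmetric powers considered here. Our proof belongs to the determinantal approach to irrationality, developed by Zudilin \cite{Zudilin} and Brown \cite{Brown}, and applied to zeta values by Fauzan \cite{Fauzan} and Fischler--Lai--Sprang--Zudilin \cite{FLSZ}.

The main point is to place many loop orders in a single Gram matrix. We use products of $m$ Bessel functions and their derivatives, for $w$ different values of $m$ comparable to $S$, with polynomial coefficients of degree $O(N)$. The matrix then has at least $wSN$ rows. Its denominators are only $e^{O(SN)}$, whatever $w$ may be, while its singular values decay geometrically. For large $w$, a good rational approximation to the moments would therefore produce a positive integer less than $1$.

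In \S\ref{sec:tools} we set up the algebra of Bessel moments (\S\ref{subsec:basic}), bound denominators (\S\ref{subsec:den}), and estimate the exact and approximate ranks of Gram matrices (\S\ref{subsec:rank}). These ingredients yield a criterion in \S\ref{subsec:crit}. From it we deduce \eqref{eq:main1} and \eqref{eq:main2} in \S\ref{subsec:dim}, and \eqref{eq:main3} in \S\ref{subsec:irr}.

\section{Moment functionals and their Gram matrices}\label{sec:tools}

\subsection{Basic properties of Bessel modules}\label{subsec:basic}
Fix $\sigma\in\{1,2\}$. Put $z=t^2$ and $\theta=t\frac{\mathrm d}{\mathrm dt}$, so that the Bessel equation reads $\theta^2u=zu$. Let $\theta$ act on $\Q[z,x,y]$ as the derivation with
\[
\theta z=2z,\qquad \theta x=y,\qquad \theta y=zx .
\]
Denote by $R_n$ the $\theta$-stable module of polynomials that are homogeneous of degree $n$ in $(x,y)$. It is free over $\Q[z]$, on the \emph{basic monomials} $x^{n-k}y^k$. For $h\in R_n$, let $h^{[i]}(t)$ be the coefficient of $\epsilon^i$ in $h(t^2,u,\theta u)$, where $u=K_0+\epsilon I_0$. Then
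\begin{equation}\label{eq:rules}
(\theta h)^{[i]}=\theta\,h^{[i]},\qquad (fg)^{[a]}=\sum_{i=0}^af^{[i]}g^{[a-i]},\qquad (z^jx^n)^{[a]}=\binom na t^{2j}I_0^aK_0^{n-a}.
\end{equation}

Three classical facts will be needed.
\begin{enumerate}[label=(BM\arabic*),ref=(BM\arabic*),leftmargin=*]
\item\label{BM1}\textbf{(Growth)} For a basic monomial $\mu\in R_n$ and $t>0$, we have
\[
|\mu^{[i]}(t)|\le C_n(1+|\log t|)^n(1+t)^ne^{-(n-2i)t}.
\]
Also $\mu^{[i]}(t)=\sum_{k=0}^nP_k(t)\log^kt$, where the $P_k$ are entire and $|P_k(t)|\le C_n(1+|t|)^{2n}e^{n|t|}$ on $\mathbb C$. These bounds follow from the asymptotic and power series expansions of $I_0$ and $K_0$ \cite{Watson}.

\item\label{BM2}\textbf{(Irreducibility)} The differential Galois group of $\theta^2u=t^2u$ over $\mathbb C(t)$ is $\mathrm{SL}_2(\mathbb C)$ \cite{Kolchin}. Hence the differential modules $\overline R_n:=R_n\otimes_{\Q[z]}\Q(z)$ are absolutely irreducible and pairwise non-isomorphic. So if the $V_m$ are finitely many finite-dimensional $\Q$-vector spaces, every $\theta$-stable $\Q(z)$-subspace of $\bigoplus_m\overline R_m\otimes_\Q V_m$ equals $\bigoplus_m\overline R_m\otimes_\Q U_m$ for some subspaces $U_m\subset V_m$.

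\item\label{BM3}\textbf{(Clebsch--Gordan Formula)} View $R_m\otimes_{\Q[z]}R_{m'}$ as the polynomials of bidegree $(m,m')$ in $(x,y)$ and $(x',y')$. Let $\pol_ih$ be the coefficient of $\epsilon^i$ in $h(z,x+\epsilon x',y+\epsilon y')$. Then
\[
\bigoplus_{k=0}^{\min\{m,m'\}}R_{m+m'-2k}\longrightarrow R_m\otimes R_{m'},\qquad (h_k)\longmapsto\sum_k(xy'-x'y)^k\pol_{m'-k}h_k
\]
is an isomorphism that commutes with $\theta$. Its matrix in the basic monomials has entries in $\Q$. It sends $x^{m+m'}$ to a non-zero multiple of $x^m\otimes x^{m'}$.
\end{enumerate}

\begin{definition}
A \emph{moment functional} on $R_n$ is a $\Q$-linear map $\lambda\colon R_n\to\R$ that vanishes on $(\theta+\sigma)R_n$. It is \emph{rational} if its values lie in $\Q$.
\end{definition}

The only moment functional on $R_0$ is zero. For $0\le a<n/2$, integration by parts and \ref{BM1} show that
\[
\Lambda_{a,n}(h):=\int_0^\infty h^{[a]}(t)\,t^{\sigma-1}\D t
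\]
is a moment functional on $R_n$.

\begin{lemma}[Bases of moments]\label{lm:basis}
Let $n\ge1$ and $\ell=\lceil n/2\rceil$. Any $\ell$ distinct elements $z^jx^n$ form a basis of $R_n/(\theta+\sigma)R_n$. Every moment functional on $R_n$ is a real linear combination of $\Lambda_{0,n},\dots,\Lambda_{\ell-1,n}$. In particular, $W_\sigma(a,n)=\Lambda_{a,n}(R_n)$, and this space is spanned by the moments belonging to any $\ell$ distinct values of $j$.
\end{lemma}

\begin{proof}
Let $b_k(j)$ be the class of $(-1)^kz^jx^{n-k}y^k$ in the quotient. Applying $\theta+\sigma$ to this element gives Broadhurst's recursion (see \cite[\S2]{BS}):
\[
(n-k)\,b_{k+1}(j)=(2j+\sigma)\,b_k(j)-k\,b_{k-1}(j+1),\qquad 0\le k\le n .
\]
By induction on $k$, the right-hand side is a combination of the $b_0(j+i)$ with $0\le i\le\lceil k/2\rceil$, in which the $i$-th coefficient is non-zero and has sign $(-1)^i$. The cases $k<n$ show that the $b_0(j)$ span the quotient. The case $k=n$ expresses $b_0(j+\ell)$ through its $\ell$ predecessors. So the quotient has dimension at most $\ell$.

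For $0\le c_1<\dots<c_\ell$, Andr\'eief's identity gives
\[
\det\big(\IKM(a,n-a;c_i)\big)_{\substack{0\le a<\ell\\1\le i\le \ell}}
=\int_{0<t_1<\dots<t_\ell}\det\Big(\frac{I_0(t_k)^a}{K_0(t_k)^a}\Big)_{a,k}\det\big(t_k^{c_i}\big)_{i,k}\prod_{k=1}^\ell K_0(t_k)^n\D t_k .
\]
Since $I_0/K_0$ is strictly increasing, both determinants in the integrand are positive (generalized) Vandermonde determinants. The left-hand side is therefore non-zero, and all the assertions follow.
\end{proof}

\subsection{Denominators of moment functionals}\label{subsec:den}
Let $\lambda$ be a rational moment functional on $R_n$, with $n\ge1$, and put $\tau=1/t$. Define a $\Q[z]$-linear map $\Phi\colon R_n\to\Q((1/z))$ by its values on basic monomials:
\begin{equation}\label{eq:Phi}
\Phi(\mu)=\sum_{j\ge0}\lambda(z^j\mu)\,z^{-j-1}.
\end{equation}
This is a formal counterpart of the Hilbert transforms in \cite{ZhouHT}. For every $h\in R_n$ and $j\ge0$, the coefficient of $z^{-j-1}$ in $\Phi(h)$ is $\lambda(z^jh)$.

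For a $\Q[z]$-linear map $p$ with values in $\Q((\tau))$, set
\begin{equation}\label{eq:Dp}
(\mathcal Dp)(h):=(\theta+2-\sigma)\,p(h)-p(\theta h).
\end{equation}
This is again $\Q[z]$-linear in $h$. Put $\Psi:=\mathcal D\Phi$. Since $\lambda(z^j\theta h)=-(2j+\sigma)\lambda(z^jh)$, all negative powers of $z$ cancel in $\Psi(h)$, so that $\Psi(h)\in\Q[z]$. For a basic monomial $\mu$ there are no positive powers either, so $\Psi(\mu)\in\Q$.

We now diagonalize $\theta$ over $\Q((\tau))$. The Bessel equation has formal solutions $v_\pm=e^{\pm t}t^{-1/2}A_\pm$, with $\theta v_\pm=e^{\pm t}t^{1/2}\widetilde A_\pm$, where
\begin{equation}\label{eq:A}
A_\pm=\sum_{k\ge0}\binom{2k}k^2\frac{k!}{32^k}(\pm\tau)^k,\qquad \widetilde A_\pm=\pm A_\pm+\tau\Big(\theta-\frac12\Big)A_\pm .
\end{equation}
Their Wro\'nskian is the constant $A_-\widetilde A_+-A_+\widetilde A_-=2$. Put $Z_\pm=\tau A_\pm y-\widetilde A_\pm x$. As $\theta$ annihilates $v_\pm y-(\theta v_\pm)x$, we have $\theta Z_\pm=(\mp t-\frac12)Z_\pm$. Conversely,
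\begin{equation}\label{eq:inv}
2x=A_+Z_--A_-Z_+,\qquad 2\tau y=\widetilde A_+Z_--\widetilde A_-Z_+ .
\end{equation}
Extend $\Phi$ and $\Psi$ by $\Q((\tau))$-linearity. For $0\le i\le n$, put $Z_i=Z_+^iZ_-^{n-i}$. The series $\phi=\Phi(Z_i)\in\tau^2\Q[[\tau]]$ and $\psi=\Psi(Z_i)\in\Q[[\tau]]$ satisfy
\begin{equation}\label{eq:scalar}
(\theta+\kappa-\delta t)\,\phi=\psi,\qquad\text{where }\kappa=2-\sigma+\frac n2,\quad \delta=n-2i .
\end{equation}

Write $d_k=\operatorname{lcm}(1,\dots,k)$. The series above are arithmetic Gevrey series in the sense of Andr\'e \cite{Andre}. What matters for us is how their denominators depend on $n$.

\begin{proposition}[Denominators]\label{prop:den}
For each rational moment functional $\lambda$ on $R_n$, there is a positive integer $C_\lambda$ such that
\[
C_\lambda(32d_n)^Ld_L^{4n}\,\frac{\lambda(z^j\mu)}{(2j)!}\in\Z\qquad\text{and}\qquad \frac{|\lambda(z^j\mu)|}{(2j)!}\le C_\lambda(j+1)^{2n+1}
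\]
for all basic monomials $\mu$ and all integers $j\ge0$, $L\ge2j+n+2$.
\end{proposition}

\begin{proof}
By \ref{BM1}, we have $\Lambda_{a,n}(z^j\mu)=O((2j+2n+1)!)$ for $a<n/2$. So the inequality follows from Lemma~\ref{lm:basis}.

Put $Q=32d_n$. Let $\mathcal S_s$ be the additive group of power series $\sum_k\alpha_k\tau^k$ such that $d_L^sQ^k\alpha_k/k!\in\Z$ for $0\le k\le L$. Expanding the beta integral shows that
\begin{equation}\label{eq:beta}
\frac{l!\,(k-l)!}{(k+1)!}=\int_0^1u^l(1-u)^{k-l}\D u\in\frac1{d_{k+1}}\Z .
\end{equation}
Since $l\binom kl=k\binom{k-1}{l-1}$, it follows that $\binom kl$ divides $d_k$. Hence $\mathcal S_s\mathcal S_{s'}\subset\mathcal S_{s+s'+1}$. By \eqref{eq:A}, the series $A_\pm$, $\tau A_\pm$ and $\widetilde A_\pm$ lie in $\mathcal S_1$. A product of $n$ of them thus lies in $\mathcal S_{2n-1}$.

Multiply $\lambda$ by a positive integer, so that $\Psi(\mu)\in\Z$ for all basic monomials $\mu$. Then $\psi\in\mathcal S_{2n-1}$ for each $i$. We claim that $\phi\in\mathcal S_{2n}$. In terms of the coefficients of $\tau^k$, equation \eqref{eq:scalar} says that
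\[
(\kappa-k)\phi_k-\delta\phi_{k+1}=\psi_k,\qquad \phi_0=0 .
\]
If $\delta\ne0$, this gives
\[
\frac{Q^{k+1}\phi_{k+1}}{(k+1)!}=-\sum_{l=0}^k\Big(\frac Q\delta\Big)^{k+1-l}\binom{\kappa-l-1}{k-l}\cdot\frac{l!\,(k-l)!}{(k+1)!}\cdot\frac{Q^l\psi_l}{l!}.
\]
Here $Q/\delta\in4\Z$. Also $4^m\binom\alpha m\in\Z$ for $\alpha\in\frac12\Z$, because $(1+4u)^{1/2}$ is a unit of $\Z[[u]]$. The claim now follows from \eqref{eq:beta}. If $\delta=0$, then $\kappa$ is an integer in $[1,L]$, and $\kappa-k$ divides $d_L$ whenever $0\le k\le L$ and $k\ne\kappa$. The one remaining coefficient $\phi_\kappa$ is a rational number independent of $L$. Multiplying $\lambda$ by a further integer makes $\phi_\kappa/\kappa!$ integral, which proves the claim.

By \eqref{eq:inv}, we conclude that $2^n\tau^k\Phi(x^{n-k}y^k)\in\mathcal S_{4n}$. The coefficient of $\tau^{2j+2+k}$ in this series is $2^n\lambda(z^jx^{n-k}y^k)$, and $2j+2+k\le L$. This gives the integrality assertion.
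\end{proof}

\begin{lemma}[Absence of rational solutions]\label{lm:nonsplit}
Let $n\ge5$. If some $\Q(z)$-linear map $\Phi_0\colon\overline R_n\to\Q(z)$ satisfies $\mathcal D\Phi_0=\Psi$, then $\lambda(x^n)=0$.
\end{lemma}

\begin{proof}
The rational functions $\varphi_k=\Phi_0(x^{n-k}y^k)$ satisfy
\[
(\theta+2-\sigma)\varphi_k-(n-k)\varphi_{k+1}-kz\varphi_{k-1}\in\Q .
\]
Suppose that their maximal pole order at a point $z_0\in\mathbb C$ is $s\ge1$, and let $k$ be the largest index attaining it. If $z_0\ne0$, the pole of order $s+1$ of $\theta\varphi_k$ cannot cancel. If $z_0=0$, the term in $z^{-s}$ cannot cancel, because $2-\sigma-2s\ne0$. So all the $\varphi_k$ are polynomials.

Put $\Xi=\Phi-\Phi_0$. Each $\Xi(Z_i)\in\Q((\tau))$ solves the homogeneous version of \eqref{eq:scalar}. It therefore vanishes if $\delta\ne0$, and is a multiple of $\tau^\kappa$ if $\delta=0$. By \eqref{eq:inv}, we get $\Xi(x^n)=O(\tau^\kappa)$, where $\kappa\ge n/2>2$. But the coefficient of $\tau^2$ in $\Xi(x^n)$ is $\lambda(x^n)$.
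\end{proof}

\begin{remark}
For even $n$, a solution of $\mathcal D\Xi=0$ takes $x^n$ to a multiple of $\tau^\kappa(A_+A_-)^{n/2}$. Up to powers of $2$, the coefficients of this series are the generalized Crandall numbers of \cite[\S3.2]{ZhouHT}. The absence of low powers of $\tau$ corresponds to the vanishing sum rules of \cite[\S3.1]{ZhouHT}.
\end{remark}

\subsection{Ranks of Gram matrices}\label{subsec:rank}
Fix integers $S\ge8$ and $w\ge1$. Choose two lists $m_1,\dots,m_w$ and $m'_1,\dots,m'_w$ of integers in $[S,2S]$, with repetitions allowed, and put
\[
\mathcal E=\bigoplus_{\alpha=1}^wR_{m_\alpha},\qquad \mathcal E'=\bigoplus_{\beta=1}^wR_{m'_\beta}.
\]
The basic monomials of $\mathcal E$ and $\mathcal E'$ are those of their summands.

\begin{definition}
A \emph{moment pairing} is a $\Q$-bilinear map $\lambda\colon\mathcal E\times\mathcal E'\to\R$ such that
\[
\lambda(zf,g)=\lambda(f,zg),\qquad \lambda(\theta f,g)+\lambda(f,\theta g)+\sigma\lambda(f,g)=0 .
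\]
It is \emph{rational} if its values lie in $\Q$. Let $\Gamma(\lambda)$ be the $w\times w$ matrix with entries $\lambda(x^{m_\alpha},x^{m'_\beta})$, the arguments being taken in the $\alpha$-th and $\beta$-th summands. We call $\lambda$ \emph{regular} if
\begin{enumerate}[label=(\roman*)]
\item $\Gamma(\lambda)$ is invertible, or
\item neither list has repetitions, and no entry of $\Gamma(\lambda)$ vanishes.
\end{enumerate}
The \emph{Gram matrix} $G_N(\lambda)$ has entries
\[
\lambda\bigg(\frac{z^j\mu}{(2j)!},\frac{z^{j'}\mu'}{(2j')!}\bigg).
\]
Its rows are indexed by $0\le j\le N$ and the basic monomials $\mu$ of $\mathcal E$. Its columns are indexed by $0\le j'\le3N$ and the basic monomials $\mu'$ of $\mathcal E'$.
\end{definition}

By \ref{BM3}, a moment pairing is the same as a finite family of moment functionals on modules $R_n$ with $n\le4S$. Regularity is an open condition on $\Gamma(\lambda)$, and is unaffected by non-zero scaling.

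The next proof follows Shidlovskii's determinant method \cite{Shidlovskii}. A related argument for scalar Hankel matrices and difference equations appears in \cite[\S5]{FLSZ}. We will need the fact that the threshold for $N$ does not depend on $\lambda$.

\begin{proposition}[Zero estimate]\label{prop:zero}
If $\lambda$ is a rational regular moment pairing and $N\ge3(\rank\mathcal E+\rank\mathcal E')$, then the rows of $G_N(\lambda)$ are linearly independent.
\end{proposition}

\begin{proof}
Define a $\Q[z]$-bilinear map $\Phi(f,g)$ as in \eqref{eq:Phi}. With $\mathcal D$ as in \eqref{eq:Dp}, the computation made there shows that
\[
\Psi(f,\cdot):=\mathcal D\big(\Phi(f,\cdot)\big)-\Phi(\theta f,\cdot)
\]
defines a $\Q[z]$-bilinear map $\Psi\colon\mathcal E\times\mathcal E'\to\Q[z]$. Let bars denote extension of scalars to $\Q(z)$. For $f\in\overline{\mathcal E}$ and a linear form $p\colon\overline{\mathcal E'}\to\Q(z)$, put
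\[
\nabla(f,p)=\big(\theta f,\ \mathcal Dp-\Psi(f,\cdot)\big),\qquad \varrho(f,p)=\Phi(f,\cdot)-p .
\]
The operator $\nabla$ obeys the Leibniz rule, preserves pairs with polynomial coordinates, and satisfies $\varrho\circ\nabla=\mathcal D\circ\varrho$.

Suppose that the rows are dependent. Then some non-zero $f_0\in\mathcal E$, of degree at most $N$ in $z$, is orthogonal to all elements of $\mathcal E'$ of degree at most $3N$. Let $p_0(\mu')$ be the polynomial part of $\Phi(f_0,\mu')$, and set $(f_k,p_k)=\nabla^k(f_0,p_0)$. Since $\theta$ raises degrees by at most one, we have
\begin{equation}\label{eq:orders}
\deg f_k\le N+k,\qquad \varrho(f_k,p_k)(\mu')=O(z^{k-3N-2})
\end{equation}
for every basic monomial $\mu'$. Let $\mathcal H$ be the $\Q(z)$-span of all the pairs $(f_k,p_k)$, and let $h$ be its dimension. This space is $\nabla$-stable, and the pairs with $k<h$ form a basis of it. Put
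\[
\mathcal H_1=\{p\mid(0,p)\in\mathcal H\},\qquad \mathcal H_2=\{f\mid(f,p)\in\mathcal H\text{ for some }p\}.
\]
Their dimensions satisfy $h_1+h_2=h$ and $h_2\ge1$. We first show that
\begin{equation}\label{eq:h2h1}
h_2\le2h_1 .
\end{equation}

Both $\mathcal H_2$ and the annihilator $\mathcal H_1^\perp\subset\overline{\mathcal E'}$ are $\theta$-stable. By \ref{BM2},
\[
\mathcal H_2=\bigoplus_m\overline R_m\otimes U_m,\qquad \mathcal H_1^\perp=\bigoplus_{m'}\overline R_{m'}\otimes U'_{m'} .
\]
Here $U_m\subset\Q^w$ is supported on the indices $\alpha$ with $m_\alpha=m$, and similarly for $U'_{m'}$. Put $U=\bigoplus U_m$ and $U'=\bigoplus U'_{m'}$. For $(f,p)\in\mathcal H$ and $g\in\mathcal H_1^\perp$, the value $\Phi_0(f,g):=p(g)$ depends only on $f$ and $g$. The $\nabla$-stability of $\mathcal H$ gives
\[
(\theta+2-\sigma)\Phi_0(f,g)-\Phi_0(\theta f,g)-\Phi_0(f,\theta g)=\Psi(f,g)\qquad\text{on }\mathcal H_2\times\mathcal H_1^\perp .
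\]
Given $\mathbf u\in U_m$ and $\mathbf u'\in U'_{m'}$, pull back $\lambda$, $\Phi$, $\Psi$ and $\Phi_0$ along
\[
R_{m+m'}\longrightarrow R_m\otimes R_{m'}\longrightarrow(R_m\otimes\mathbf u)\otimes(R_{m'}\otimes\mathbf u').
\]
By \ref{BM3}, this map has constant coefficients and commutes with $\theta$. So Lemma~\ref{lm:nonsplit} applies, and yields $\mathbf u^{\mathsf T}\Gamma(\lambda)\mathbf u'=0$. In case (i) of regularity, it follows that $\dim U+\dim U'\le w$. In case (ii), $U\neq0$ and $U'$ are coordinate subspaces, so $U'=0$ and the same inequality holds. Thus
\[
h_2\le(2S+1)\dim U,\qquad h_1\ge(S+1)(w-\dim U')\ge(S+1)\dim U,
\]
which proves \eqref{eq:h2h1}.

Now choose $h_2$ coordinates of $f$ that are independent on $\mathcal H_2$, and $h_1$ coordinates $p(\mu')$ that are independent on $\mathcal H_1$. Together they are independent on $\mathcal H$. Evaluating them on the pairs $(f_k,p_k)$ with $k<h$, we obtain an $h\times h$ matrix whose determinant is a non-zero polynomial in $z$.

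On $\mathcal H_2$, each $\Phi(f,\mu')$ is a $\Q((1/z))$-linear combination of the chosen coordinates of $f$. We may therefore replace $p_k(\mu')$ by $-\varrho(f_k,p_k)(\mu')$ without changing the determinant. By \eqref{eq:orders} and \eqref{eq:h2h1}, its degree is at most
\[
h_2(N+h)+h_1(h-3N-2)\le h_1(3h-N-2)<0 .
\]
This is a contradiction.
\end{proof}

The pairings that come from actual integrals are very close to having small rank.

\begin{definition}
An \emph{evaluation} of $\mathcal E$ is a map $\ev(f)=\sum_\alpha f_\alpha^{[i_\alpha]}$, where the $f_\alpha$ are the components of $f$ and the $i_\alpha$ are fixed integers in $[0,S/4]$. Evaluations of $\mathcal E'$ are defined in the same way. A \emph{Bessel pairing with $\nu$ terms} is a pairing of the form
\[
\Lambda(f,g)=\sum_{k=1}^\nu\int_0^\infty\ev_k(f)\,\ev'_k(g)\,t^{\sigma-1}\D t .
\]
By \eqref{eq:rules} and \ref{BM1}, it is a moment pairing.
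\end{definition}

\begin{proposition}[Approximate rank]\label{prop:approx}
Let $\Lambda$ be a Bessel pairing with $\nu$ terms. The entries of $G_N(\Lambda)$ are $O(1)$. For all $N$ and all real $T\ge T_0(S)$, there is a real matrix $G^\flat$ with
\[
\rank G^\flat\le60\,\nu\,T\log S,
\]
whose entries differ from those of $G_N(\Lambda)$ by $O(e^{-T})$. The implied constants depend only on $S$ and $\nu$.
\end{proposition}

\begin{proof}
It suffices to treat $\nu=1$. Let $F$ be the evaluation of some $z^j\mu/(2j)!$, with $\mu\in R_m$. We have $|t|^{2j}/(2j)!\le e^{|t|}$ and $m-2i\ge S/2$. So \ref{BM1} gives, uniformly in $j$,
\begin{gather}
F(t)=O\big((1+|\log t|)^{2S}e^{-St/4}\big)\qquad(t>0),\label{eq:Fdecay}\\
F(t)=\sum_{k=0}^{2S}P_k(t)\log^kt,\qquad P_k\text{ entire},\quad P_k(t)=O(e^{3S|t|}).\label{eq:Fgrowth}
\end{gather}
By \eqref{eq:Fdecay}, the entries are bounded, and the range $t>t_1:=3T/S$ contributes only $O(e^{-T})$ to each of them. We approximate $F$ on $(0,t_1]$ piece by piece.

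On $(0,t_1e^{-S}]$, replace each $P_k$ by the first $\lceil10T/S\rceil$ terms of its Taylor series. Cauchy's estimate on the circle $|t|=t_1$ bounds the error in $P_k$ by $O(e^{9T}e^{-10T})$.

On $(t_1e^{-S},t_1]$, use the variable $\eta=\log(t/t_1)-1\in(-S-1,-1]$, in which $F$ is entire. Cover this range by the intervals $(-2^{l+1},-2^l]$ with $0\le l\le\log_2S$. The $l$-th interval is the middle third of a diameter of the disc $|\eta+3\cdot2^{l-1}|\le3\cdot2^{l-1}$. On this disc we have $|t|\le et_1$ and $|\log t|=O(\log T)$. As $9e<25$, we get $|F|\le e^{25T}$ there from \eqref{eq:Fgrowth}, once $T$ is large. Replace $F$ on the interval by the first $\lceil25T\rceil$ terms of its Taylor series in $\eta$ about the center. The error is at most $\frac32(e/3)^{25T}\le e^{-T}$.

We have approximated $F$ on $(0,t_1]$ with error $O((1+|\log t|)^{2S}e^{-T})$. The approximant lies in a space of functions that does not depend on $F$. For $S\ge8$ and large $T$, the dimension of this space is at most
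\[
(2S+1)\lceil10T/S\rceil+(1+\log_2S)\lceil25T\rceil\le60\,T\log S .
\]
Define $G^\flat$ by integrating over $(0,t_1]$ only, with each row function replaced by its approximant. The rank bound is then clear. The error bound follows from \eqref{eq:Fdecay}, applied to the column functions.
\end{proof}

\section{Applications to linear independence of Bessel moments}

\subsection{A criterion}\label{subsec:crit}
We keep the notation of \S\ref{subsec:rank}. By \ref{BM3} and Lemma~\ref{lm:basis}, the values of a moment pairing span a finite-dimensional space over $\Q$.

\begin{theorem}[Simultaneous approximation]\label{thm:crit}
Let $\Lambda$ be a regular Bessel pairing with $\nu$ terms, and let $\xi_1,\dots,\xi_s$ be a basis for the $\Q$-span of its values. Let $r\ge1$ be a real number such that
\begin{equation}\label{eq:Dirichlet}
\max_{1\le i\le s}|q\xi_i-p_i|\le q^{-1/r}
\end{equation}
has solutions in integers with arbitrarily large $q$. Then
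\[
r\ge\frac1{500}\sqrt{\frac{w}{\nu\log S}} .
\]
In particular, the dimension $s$ satisfies the same lower bound.
\end{theorem}

\begin{proof}
The last assertion follows from the first, because Dirichlet's theorem permits $r=s$.

Write $\Lambda=\sum_i\xi_i\lambda_i$. The $\lambda_i$ are rational moment pairings, since the $\xi_i$ are linearly independent over $\Q$. Below, $q$ tends to infinity through solutions of \eqref{eq:Dirichlet}, and implied constants may depend on all the other data. Put
\[
N=\Big\lfloor\frac{\log q}{400rS}\Big\rfloor,\qquad X=200SN .
\]
Then $q=O(e^{2rX})$ and $|q\xi_i-p_i|\le e^{-2X}$.

By \ref{BM3}, an entry of $G_N(\lambda_i)$ is $\binom{2j+2j'}{2j}$ times a fixed rational combination of numbers covered by Proposition~\ref{prop:den}, with $n\le4S$ and $j+j'\le4N$. Take $L=8N+4S+2$. For a suitable positive integer $C$ independent of $N$, the integer
\[
\Delta=C\,(32d_{4S})^Ld_L^{16S}
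\]
clears the denominators of all the $G_N(\lambda_i)$. Since $d_k<3^k$ \cite{Hanson} and $S\ge8$, we have $\Delta\le e^{180SN}$ for large $N$. The entries of $G_N(\lambda_i)$ have absolute value at most $2^{8N}N^{O(1)}\le e^{SN}$.

Now let $\lambda=\sum_ip_i\lambda_i$. As $\Gamma(\lambda)/q$ tends to $\Gamma(\Lambda)$, the pairing $\lambda$ is regular for large $q$. By Proposition~\ref{prop:zero}, the integer matrix $M=\Delta\,G_N(\lambda)$ has independent rows. Hence
\begin{equation}\label{eq:lower}
\det(MM^{\mathsf T})\ge1 .
\end{equation}

Apply Proposition~\ref{prop:approx} with $T=(2r+2)X$. All our matrices have $O(N)$ rows and columns. For large $q$, we therefore have, in operator norm,
\begin{align*}
\|M-\Delta q\,G_N(\Lambda)\|&=O(Ne^{181SN-2X})\le\tfrac12e^{-X},\\
\|\Delta q\,(G_N(\Lambda)-G^\flat)\|&=O(Ne^{180SN+2rX-T})\le\tfrac12e^{-X},\\
\|M\|&=O(Ne^{180SN+2rX})\le e^{(2r+1)X}.
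\end{align*}
Let $\rho=\rank G^\flat$, and let $D\ge wSN$ be the number of rows of $M$. The first two estimates show that at most $\rho$ of the $D$ singular values of $M$ exceed $e^{-X}$. By \eqref{eq:lower}, the product of all these singular values is at least $1$. So $(2r+1)X\rho-X(D-\rho)\ge0$, and
\[
wSN\le D\le(2r+2)\rho\le60\nu(2r+2)^2X\log S\le192000\,\nu r^2SN\log S .
\]
Since $192000<500^2$, the theorem follows.
\end{proof}

\subsection{Lower bounds for dimensions}\label{subsec:dim}
We first keep the number of $I_0$ factors fixed.

\begin{theorem}[Fixed number of $I_0$ factors]\label{thm:row}
Let $a\ge0$ and $S\ge\max\{8,4a\}$ be integers. If $\mathcal M$ and $\mathcal M'$ are sets of $w\geq1$ integers in $[S,2S]$, then
\begin{equation}\label{eq:sumset}
\dim_\Q\sum_{n\in\mathcal M+\mathcal M'}W_\sigma(a,n)\ge\frac1{500}\sqrt{\frac{w}{(a+1)\log S}} .
\end{equation}
In particular, \eqref{eq:main1} holds for every integer $B\ge\max\{32,16a\}$.
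\end{theorem}

\begin{proof}
Take $\mathcal M$ and $\mathcal M'$ as the two lists. For $f\in R_m$ and $g\in R_{m'}$, set $\Lambda(f,g)=\Lambda_{a,m+m'}(fg)$. By \eqref{eq:rules}, this is a Bessel pairing with $a+1$ terms. The entries of $\Gamma(\Lambda)$ are
\[
\binom{m+m'}a\IKM(a,m+m'-a;\sigma-1)>0,
\]
so $\Lambda$ is regular. By Lemma~\ref{lm:basis}, its values span the space in \eqref{eq:sumset}. Now apply Theorem~\ref{thm:crit}.

For \eqref{eq:main1}, take $S=\lfloor B/4\rfloor$ and $\mathcal M=\mathcal M'=\Z\cap[S,2S]$, so that $w\ge B/4$.
\end{proof}

Allowing the number of $I_0$ factors to vary enlarges the Gram matrix by a further factor of order $S$, with the same bound on denominators.

\begin{theorem}[All Bessel moments]\label{thm:all}
The inequality \eqref{eq:main2} holds for every integer $B\ge32$.
\end{theorem}

\begin{proof}
Put $S=\lfloor B/4\rfloor$. Let $\mathcal E=\mathcal E'$ have one summand $R_m$ for each pair of integers $(m,i)$ with $S\le m\le2S$ and $0\le i\le S/4$. There are $w\ge(S+1)^2/4\ge B^2/64$ such pairs. Let $\ev$ act on the summand $(m,i)$ by $f\mapsto f^{[i]}$, and set
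\[
\Lambda(f,g)=\int_0^\infty\ev(f)\ev(g)\,t^{\sigma-1}\D t .
\]

The matrix $\Gamma(\Lambda)$ consists of the inner products of the functions $\binom miI_0^iK_0^{m-i}$ in $L^2(t^{\sigma-1}\mathrm dt)$. These functions are linearly independent. Indeed, by continuation around $t=0$, a polynomial identity $P(I_0,K_0)=0$ would give $P(I_0,K_0+2\pi\sqrt{-1}\,kI_0)=0$ for all $k\in\Z$, which forces $P=0$. So $\Gamma(\Lambda)$ is positive definite, and $\Lambda$ is regular.

It remains to locate the values of $\Lambda$. Let $f\in R_m$ and $g\in R_{m'}$, and put $a=i+i'$ and $b=m+m'-a$. Then $a<b$ and $a+b\le B$. The product $f^{[i]}g^{[i']}$ comes from an element of $R_b\otimes R_a$ through the substitution
\[
(x,y,x',y')=(K_0,\theta K_0,I_0,\theta I_0),
\]
which turns $xy'-x'y$ into $1$. By \ref{BM3}, the product equals $\sum_{k=0}^ah_k^{[a-k]}$ for some $h_k\in R_{a+b-2k}$. Its integral against $t^{\sigma-1}\mathrm dt$ thus lies in $\sum_kW_\sigma(a-k,a+b-2k)$. Theorem~\ref{thm:crit}, with $\nu=1$, now gives \eqref{eq:main2}.
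\end{proof}

\subsection{Irrationality of a positive proportion of moments}\label{subsec:irr}
The freedom to choose arbitrary sets in Theorem~\ref{thm:row} yields many more irrational moments than \eqref{eq:main1} would suggest. The case $V=\Q$ of the next theorem is \eqref{eq:main3}. One may also take for $V$ any real number field.

\begin{theorem}[Irrational Bessel moments]\label{thm:irr}
Fix $a\ge0$, $\sigma\in\{1,2\}$, and a $\Q$-subspace $V\subset\R$ of finite dimension $v\ge1$. Let $\mathcal N$ be the set of integers $n>2a$ for which
\[
\#\{j\in\Z_{\ge0}\mid\IKM(a,n-a;2j+\sigma-1)\in V\}<\frac n2 .
\]
Then the lower density of $\mathcal N$ is at least $10^{-7}/((a+1)v^2)$. Moreover, for all large $n$, the set $\mathcal N$ meets the interval $[n,\,n+10^6(a+1)v^2\log n]$.
\end{theorem}

\begin{proof}
If $n>2a$ and $n\notin\mathcal N$, then $W_\sigma(a,n)\subset V$ by Lemma~\ref{lm:basis}. Let $S$ be large, and put
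\[
\gamma=500^2(a+1)v^2,\qquad w=\lfloor\gamma\log S\rfloor+1 .
\]
The right-hand side of \eqref{eq:sumset} then exceeds $v$. Hence
\begin{equation}\label{eq:hit}
(\mathcal M+\mathcal M')\cap\mathcal N\ne\varnothing
\end{equation}
for all sets $\mathcal M,\mathcal M'$ of $w$ integers in $[S,2S]$. Taking $S=\lceil n/2\rceil$ and $\mathcal M=\mathcal M'=\{S,\dots,S+w-1\}$ proves the assertion about intervals.

Put $\varepsilon=1/(8\gamma)$, and suppose that $\mathcal N$ has at most $\varepsilon S$ elements in $[2S,4S]$. Choose $\mathcal M$ uniformly at random among the sets of $w$ integers in $[S,2S]$. For a fixed integer $m'\in[S,2S]$, the probability that $\mathcal M+m'$ avoids $\mathcal N$ is at least
\[
\prod_{k=0}^{w-1}\Big(1-\frac{\varepsilon S}{S+1-k}\Big)\ge(1-2\varepsilon)^w\ge e^{-4\varepsilon w}\ge\frac1{e\sqrt S}.
\]
So for some $\mathcal M$ there are at least $\sqrt S/e\ge w$ such integers $m'$. This contradicts \eqref{eq:hit}. Therefore $\mathcal N$ has more than $S/(8\gamma)$ elements up to $4S$, for every large $S$. Its lower density is at least $1/(32\gamma)$, which exceeds the stated bound.
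\end{proof}

\begin{remark}
Take $a=0$ and $V=\Q$. For all large $B$, at least $5\times10^{-8}B^2$ of the $B^2$ integrals
\[
\int_0^\infty[K_0(t)]^nt^{2j+1}\D t,\qquad 1\le n\le B,\quad 0\le j<B,
\]
are irrational. The same holds with $t^{2j}$ in place of $t^{2j+1}$, and hence for the Ising-class integrals of either parity.
\end{remark}

This settles Problems~\ref{pb:dim} and~\ref{pb:irr}. Two limitations remain. The known upper bounds for the dimensions in \eqref{eq:main1} and \eqref{eq:main2} have orders $B^2$ and $B^3$, so our lower bounds leave a wide gap. Also, the method needs a number of loop orders at least proportional to $\log n$, so it cannot single out any one of them. In particular, it does not decide whether $\IKM(0,5;1)$ is irrational.

\end{document}
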